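# Regularity of Monge's optimal map in dimension three: the sphere and convex bodies

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study optimal transportation for Monge's cost $d(x,y)$ on the round sphere and in Euclidean space of dimension three. For positive Hölder densities whose difference changes sign nondegenerately across the boundary of a convex set, the monotone optimal map is a homeomorphism and the transport density is continuous. Between two disjoint strictly convex bodies, the transport density is continuous, and the map is locally Hölder continuous away from the endpoints of transport rays. The earlier continuity theorems are planar. The proof reduces the problem to a nonlocal, fully nonlinear elliptic equation in two variables and shows that its solutions have no singular points.

## 1 Introduction

### 1.1 Monge's problem on the sphere and in Euclidean space

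Let $M$ be $\mathbb R^n$ or the unit sphere $\mathbb S^n\subset\mathbb R^{n+1}$, with distance $d$. Let $f,g$ be probability densities on $M$. An optimal map for a cost $c$ minimizes
$$\int_M c(x,T(x))\,f(x)\,dx$$
among the maps $T$ that push $f$ forward to $g$.

For $c=d^2/2$, regularity is due to Caffarelli [Ca] in $\mathbb R^n$. On the sphere it is due to Loeper [Lo], who built on the work of Ma, Trudinger and Wang [MTW]. Hölder continuity has recently been extended to all compact manifolds satisfying the weak Ma–Trudinger–Wang condition [OA]. In all these results the gradient of a potential determines the map.

This fails for the cost $c=d$ of Monge's memoir [Mo]. The potential gives the direction in which mass moves, along segments called transport rays, but it does not give the distance travelled. Optimal maps exist [EG, CFM, TW, Am, FM1] but are not unique. The canonical one is the *monotone map* $T$, which preserves the order on each ray. The amount of traffic is measured by the *transport density* $\sigma$.

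Fragalà, Gelli and Pratelli [FGP] treated positive continuous densities on two disjoint convex bodies of the plane. They proved that $\sigma$ is continuous, and that $T$ is continuous away from the endpoints of rays. Li, Santambrogio and Wang [LSW1] approximated the cost by $(\varepsilon^2+d^2)^{1/2}$, to which [MTW] applies. They showed that no uniform Lipschitz estimate holds, and singled out continuity as the open question. Further obstructions to Hölder and Sobolev estimates are given in [CI, Dw]. Continuity in the plane, under conditions on the domains and the densities, is proved in [LSW2]. We know of no earlier continuity theorem of this kind in dimension three.

**From the plane to space.** In the plane, neighbouring rays are ordered, and the balance of mass is an ordinary differential equation. In space it is an equation of Monge–Ampère type for the surfaces orthogonal to the rays. Its coefficients depend on where each ray ends, which is decided by focusing or by collision with other rays. The equation is therefore nonlocal, and it degenerates on rays that carry little mass.

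**Organization of the paper.** Section 2 states the results and Section 3 recalls the structure of transport rays. Section 4 derives the equation, Section 5 proves regularity for it, and Section 6 deduces the global statements.

## 2 Results

Throughout, $n\in\{2,3\}$ and $h=f-g$. The densities are Hölder continuous with exponent $\alpha\in(0,1]$. A subset of the sphere is convex if it contains the minimizing segment between any two of its points that are not antipodal.

The proof borrows four ideas: Savin's improvement of flatness [Sa], the convex envelope method of Alvarez, Lasry and Lions [ALL], the doubling of variables [CIL], and the quasiregularity of gradients in two variables [Ni]. The method does not reach $n\ge4$, and it uses the sign condition stated below.

### 2.1 Densities with a common support

Let $\Omega$ be $\mathbb S^n$ or a bounded convex open subset of $\mathbb R^n$. Let $f,g\in C^\alpha(\overline\Omega)$ be positive, and set them equal to zero off $\Omega$. We assume:

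**(H)** There is a compact convex set $K\subset M$, with nonempty interior and nonempty boundary $\Sigma$, such that $h\ge0$ on $K$ and $h\le0$ off $K$. Near each point of $\Sigma\cap\Omega$, either $h\equiv0$, or $|h|$ is comparable to $d(\cdot,\Sigma)^k$ for some $k>0$.

For instance, (H) holds if $h$ is $C^1$, the set $\{x\in\Omega:h(x)\ge0\}$ is convex, and $\nabla h\ne0$ wherever $h=0$.

**Theorem 2.1.** *Under (H):*

1. *the monotone optimal map $T$ is a homeomorphism of $\Omega$;*
2. *the transport density $\sigma$ is continuous on $\Omega$;*
3. *both are locally Hölder continuous on $\Omega\cap\{\sigma>0\}$, and $T(x)=x$ at the other points of $\Omega$.*

### 2.2 Two convex bodies

Let $\Omega_0,\Omega_1$ be convex open sets with disjoint compact closures. On the sphere, each closure is assumed to lie in an open hemisphere. Let $f\in C^\alpha(\overline\Omega_0)$ and $g\in C^\alpha(\overline\Omega_1)$ be positive, and zero off $\Omega_0$ and $\Omega_1$ respectively. Let $\Omega_i'$ be the set of points of $\Omega_i$ that are interior to a ray meeting both $\Omega_0$ and $\Omega_1$.

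**Theorem 2.2.**

1. *The set $\Omega_i'$ is open and has full measure in $\Omega_i$. The map $T$ is a homeomorphism from $\Omega_0'$ onto $\Omega_1'$, and both $T$ and $T^{-1}$ are locally Hölder continuous.*
2. *If the bodies are strictly convex, then $\Omega_i\setminus\Omega_i'$ consists only of endpoints of rays, and $\sigma$ is continuous on $M$.*

Endpoints have to be excluded, since two rays with different directions can start from the same point.

In this second setting we fix a compact convex set $K$ that contains $\overline\Omega_0$ in its interior and misses $\overline\Omega_1$. Then $h\equiv0$ near $\Sigma=\partial K$.

In either setting, call a ray *active* if its interior contains a point where $h>0$ and a point where $h<0$. Both theorems follow from the next one, in which $u$ is the potential normalized in Section 3.

**Theorem 2.3.** *Every interior point of an active ray has a neighbourhood covered by interiors of active rays. In this neighbourhood $u\in C^{2,\beta}$ and $\sigma\in C^\beta$, with $\beta=\alpha/4$.*

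## 3 Transport rays: from the potential to the monotone map

A *potential* is a $1$-Lipschitz function $u$ that minimizes $\int uh$. A *ray* is a maximal nontrivial segment along which $u$ increases at unit speed. A limit of segments of rays is a point or a segment of a ray.

**Theorem 3.1** ([CFM], [FM1], [Kl, Theorems 1.4 and 1.5]).

1. *An interior point of a ray lies on no other ray. There $u$ is differentiable, and $\nabla u$ is the unit tangent. The endpoints of rays form a null set.*
2. *The function $h$ vanishes almost everywhere off the rays. On their union, the volume disintegrates into measures $J(s)\,ds$ carried by the rays, where $s$ is arclength.*
3. *On almost every ray, $J^{1/(n-1)}$ is positive and concave in the interior, and $\int hJ\,ds=0$.*

We call the rays in point 3 *generic*. On a generic ray $\gamma:(a,b)\to M$, the transport density and the monotone map $T(\gamma(s))=\gamma(s')$ are given by
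$$\sigma(\gamma(s))J(s)=\int_a^s hJ=\int_s^{s'}gJ. \tag{3.1}$$
Off the rays, $\sigma=0$ and $T=\mathrm{id}$. Neither depends on the choice of $u$, since all potentials share the segments along which mass moves; see [FM2, San]. By concavity, for every finite $s_1\in[a,b]$,
$$J(s)\,|s-s_1|^{1-n}\ \text{ is nonincreasing as $s$ moves away from $s_1$ on either side.} \tag{3.2}$$

We normalize the potential so that
$$u(x)=\min_{\zeta\in\Sigma}\big(u(\zeta)+d(\zeta,x)\big)\ \ (x\notin K),\qquad u(x)=\max_{\zeta\in\Sigma}\big(u(\zeta)-d(\zeta,x)\big)\ \ (x\in K). \tag{3.3}$$
This is possible because the right-hand sides define a $1$-Lipschitz function that is at least $u$ off $K$ and at most $u$ on $K$. It is therefore again a potential.

Every point outside $K$ now lies on a ray coming from $\Sigma$, and every interior point of $K$ lies on a ray that continues to $\Sigma$. In particular, every ray starts in $K$, and almost every point is interior to a generic ray.

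If a ray on the sphere has length $\pi$, then $u$ is the distance from its initial point plus a constant. In that case $J=\sin^{n-1}s$, and Theorem 2.3 follows directly from (3.1). In Sections 4 and 5 we exclude this case. Each ray then meets $K$ in an initial segment.

## 4 The balance of mass as an equation in two variables

Let $D=[-\rho,\rho]^2$ and $\varphi\in C(D)$. For $z$ in the interior of $D$ and $p\in\mathbb R^2$, put
$$\kappa(z,p;z')=\frac{2\big(\varphi(z')-\varphi(z)-p\cdot(z'-z)\big)}{|z'-z|^2}.$$
Let $\kappa^-(z,p)$ and $\kappa^+(z,p)$ be its infimum and supremum over $z'\in D\setminus\{z\}$. When both are finite, $p=\nabla\varphi(z)$, and we write $\kappa^\pm(z)$ and $\ell_z=(z,\varphi(z),p)$. For $m^-\le m^+$ set
$$I(m^-,m^+)=\{t:1+tm^->0,\ 1+tm^+>0\},\qquad I(z)=I(\kappa^-(z),\kappa^+(z)).$$

We use a standard fact. On a set where $\kappa^\pm$ are bounded, $\nabla\varphi$ is locally Lipschitz. At almost every point of such a set, $\varphi$ has a second-order expansion, and its Hessian is the differential of $\nabla\varphi$.

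**Proposition 4.1.** *To an active ray one can associate $\varphi\in C(D)$ and a bounded function $H(t,\ell)$, defined for $\ell\in\mathbb R^5$ near $0$ and zero for large $|t|$, with the following properties.*

**P1.** *We have $\varphi(0)=0$ and $\nabla\varphi(0)=0$, and $\kappa^\pm(0)$ are finite. Moreover*
$$\int|H(t,\ell)-H(t,\ell')|\,dt\le C|\ell-\ell'|^\alpha .$$
*The function $H(\cdot,\ell)$ is nonnegative before a time $t_\ell$ and nonpositive after it, where $t_0=0$ and $t_\ell\to0$ as $\ell\to0$.*

**P2.** *The function $h_0=H(\cdot,0)\mathbf 1_{I(0)}$ is nontrivial on both sides of $0$. Let $[\delta^-,\delta^+]$ be the largest interval containing $0$ on which it vanishes almost everywhere. Either $\delta^-<0<\delta^+$ (the gap case), or $|h_0(t)|\asymp|t|^k$ near $0$ (the power case).*

**P3.** *For each $\tau>\delta^+$ there is $\tau'<\delta^-$ such that, for $(z,p)$ small depending on $\tau$,*
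$$1+\tau\kappa^-(z,p)\ge0\ \Longrightarrow\ 1+\tau'\kappa^+(z,p)\ge0.$$
*In the power case, $|\tau'|\ge c|\tau|$ for small $\tau$. The same holds with positive and negative times, and $\kappa^-$ and $\kappa^+$, exchanged.*

**P4.** *Fix $\tau^-<\delta^-$ and $\tau^+>\delta^+$. At almost every $z$ such that $\tau^\pm\in I(z)$ and $\ell_z$ is small,*
$$\int_{I(z)}H(t,\ell_z)\,\det\big(1+tD^2\varphi(z)\big)\,dt=0. \tag{4.1}$$

The rest of this section proves the proposition. We write the proof for $n=3$. For $n=2$ the same construction gives a function of one variable $z_1$, and we let $\varphi$ and $H$ be independent of $z_2$ and $p_2$. This replaces $\kappa^-$ by $\min(\kappa^-,0)$ and $\kappa^+$ by $\max(\kappa^+,0)$. It changes neither $I(z)$ nor the determinant, so P1–P4 persist.

### 4.1 Construction of a system of coordinates

Let $R$ be an active ray and $x_*$ the point where it leaves $K$. Since $R$ passes through the interior of $K$, it crosses $\Sigma$ transversally at $x_*$.

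Write points of $\mathbb R^n$ as $(x',x_n)$ and points of $\mathbb S^n$ as $(x_0,x',x_n)$. We may assume that $R$ lies on $\gamma(s)=(0,s)$, respectively $\gamma(s)=(\cos s,0,\sin s)$, with $u(\gamma(s))=s$ on $R$. On the sphere we may also assume $|s|<\pi/2$ on $R$.

For $(x,v)\in M\times\mathbb R$, let $(N,V)=(1,v)$ in the Euclidean case. On the sphere let $(N,V)=(\frac12(x_0+\cos v),\sin v)$, and restrict to $N>0$, $|v|<\pi/2$. We use the classical conformal chart of Minkowski space,
$$t=\frac{V+x_n}{2N}-t_*,\qquad y=\frac{x'}N,\qquad w=\frac{V-x_n}N,$$
where $t_*$ is chosen so that $t=0$ at $(x_*,u(x_*))$.

For two points, a direct computation shows that $|\Delta y|^2-2\Delta t\,\Delta w$ equals $d^2-(\Delta v)^2$, respectively $2(\cos\Delta v-\cos d)/(N\tilde N)$. Hence
$$|\Delta y|^2-2\Delta t\,\Delta w\ \text{ has the sign of }\ d-|\Delta v|. \tag{4.2}$$
In particular it is nonnegative for two points of the graph $\mathcal G$ of $u$.

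By (4.2), the curves $s\mapsto(\tilde\gamma(s),s+\text{const})$, with $\tilde\gamma$ a unit-speed geodesic, become null lines. Those near $R$ have the form
$$\ell(t)=\big(t,\ z+tp,\ w_0+\tfrac t2|p|^2\big),\qquad \ell=(z,w_0,p),$$
and $R$ corresponds to $\ell=0$. We also write $\ell(t)=(x_\ell(t),v_\ell(t))$. The function $v_\ell-u\circ x_\ell$ is nondecreasing, and it vanishes exactly where $\ell$ lies in $\mathcal G$.

Let $t_\ell$ be the time at which $x_\ell$ leaves $K$. Let $[\delta^-,\delta^+]$ be the largest interval of times containing $0$ on which $h$ vanishes almost everywhere along $R$. The alternative in P2 then follows from (H) and transversality.

**The function $\varphi$.** The curve $w\mapsto(0,z,w)$ is also a null line. For small $z$ it projects to a geodesic passing near $x_*$ in nearly the direction opposite to $R$. Along it $v-u$ is nondecreasing, and for $z=0$ it changes sign strictly at $w=0$. So $v-u$ has a zero near $w=0$.

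This zero is unique for small $z$. Otherwise a piece of the geodesic would belong to a ray. Within a fixed distance of $x_*$, the geodesic crosses $\Sigma$ once, from outside $K$ to inside. By (3.3), a ray through one of its outer points contains an earlier point of $\Sigma$, and a ray through one of its inner points contains a later one. The ray therefore has length bounded below. Letting $z\to0$ would give a ray through $x_*$ opposite to $R$, which is impossible.

Call the zero $\varphi(z)$. It is continuous on a small square $D$. If $\ell=(z,\varphi(z),p)$, then for the two points $\ell(t)$ and $(0,z',\varphi(z'))$ we have
$$|\Delta y|^2-2\Delta t\,\Delta w=|z'-z|^2\big(1+t\kappa(z,p;z')\big). \tag{4.3}$$
Taking $\ell=0$ gives the assertions about $\varphi$ in P1.

### 4.2 Rays that carry mass are long on both sides

**Lemma 4.2.** *Let $\tau>\delta^+$ be an interior time of $R$. There is $\tau'<\delta^-$ such that every ray whose line $\ell$ is small enough, and which contains the time $\tau$, contains the time $\tau'$. In the power case, $|\tau'|\ge c\tau$ for small $\tau$. The symmetric statement holds for $\tau<\delta^-$.*

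*Proof.* Take such rays with $\ell_j\to0$. They contain their exit points from $K$, so their points at time $(\tau+\delta^+)/2$ are interior. Almost all points near such a point lie on generic rays coming from $\Sigma$, and these converge to segments of the $j$-th ray. It is therefore enough to bound the initial times of generic rays that contain a time close to $(\tau+\delta^+)/2$. Let $s_1$ be the corresponding arclength.

On such a ray $h$ is first nonnegative and then nonpositive. By (3.2), for some $c_j>0$,
$$0=\int_a^bhJ\le\int_a^{s_1}hJ\le c_j\int_a^{s_1}h\,(s_1-s)^{n-1}ds.$$
Thus every limit $a_\infty$ of the initial points satisfies
$$\int_{a_\infty}^{s_1}h(\gamma(s))\,(s_1-s)^{n-1}ds\ge0.$$
The part of this integral after $x_*$ is strictly negative. So the time of $a_\infty$ precedes $\delta^-$ by a definite amount.

In the power case, measure $s$ from $x_*$. The inequality gives $|a_\infty|^{k+1}(s_1+|a_\infty|)^{n-1}\ge cs_1^{k+n}$, and hence $|a_\infty|\ge cs_1$.

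For $\tau<\delta^-$ we argue in the same way with $0\ge\int_{s_1}^bhJ\ge c_j\int_{s_1}^bh\,(s-s_1)^{n-1}ds$. ∎

### 4.3 Collisions with distant rays

Let $[a_R,b_R]$ be the time interval of $R$. If $R$ is unbounded, cut it off at any time beyond the support of $h$. For small $\eta>0$, put $\mathcal J=[a_R-\eta,b_R+\eta]$ and
$$\Sigma^+=\{\zeta\in\Sigma:d(\zeta,R)\ge\eta\},\qquad \Sigma^-=\{\zeta\in\Sigma:d(\zeta,x_*)\ge\eta\},$$
$$e^\pm(t,\ell)=\max_{\zeta\in\Sigma^\pm}\Big[\pm\big(v_\ell(t)-u(\zeta)\big)-d(\zeta,x_\ell(t))\Big].$$
For $t\in\mathcal J$, set $\chi(t,\ell)=1$ if either $t>t_\ell$ and $e^+\le0$, or $x_\ell(t)\in K$ and $e^-\le0$. Set $\chi=0$ in all other cases.

At interior times of $R$ we have $e^\pm(t,0)<0$. So $\chi=1$ at these times when $\ell$ is small.

**Lemma 4.3.** *For small $\ell,\ell'$, we have $\int|\chi(t,\ell)-\chi(t,\ell')|\,dt\le C|\ell-\ell'|$.*

*Proof.* The entry and exit times of $K$ are Lipschitz in $\ell$, because $R$ meets the interior of $K$. The functions $e^\pm$ are Lipschitz in $(t,\ell)$ and monotone in $t$. It suffices to show that $|\partial_te^\pm|\ge c$ almost everywhere on the relevant interval, wherever $|e^\pm|\le c$.

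The modulus of this derivative is comparable to $1-\cos\vartheta$. Here $\vartheta$ is the angle between $\dot x_\ell$ and the direction away from a maximizer $\zeta$ (for $e^+$), or towards it (for $e^-$). Suppose that $\vartheta$, $e^\pm$ and $\ell$ tend to zero along a sequence. The limit point is then $\zeta=\gamma(s)$, with $u(\zeta)=s$ and $|u(\zeta)-u(x_*)|=d(\zeta,x_*)$. Hence $\zeta\in R$.

For $e^+$ this contradicts $\zeta\in\Sigma^+$. For $e^-$ it forces $\zeta$ to be the initial point of $R$. The approximating geodesics would then start in $K$, pass through $\Sigma$, and afterwards enter the interior of $K$. This contradicts convexity. ∎

**Lemma 4.4.** *Let $\eta$ be small enough, and let $\tau^-<\delta^-$ and $\tau^+>\delta^+$. If $\ell=(z,\varphi(z),p)$ is small depending on $\tau^\pm$, then for $t\in\mathcal J\setminus(\tau^-,\tau^+)$,*
$$\ell(t)\in\mathcal G\iff\chi(t,\ell)=1\ \text{ and }\ 1+t\kappa(z,p;z')\ge0\ \text{ for all }z'.$$
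*The implication from left to right holds for all $t\in\mathcal J$.*

*Proof.* The last assertion follows from the Lipschitz property of $u$, from (4.2) and (4.3), and from the fact that rays start in $K$.

Suppose now that $t\ge\tau^+$ and $\ell(t)\notin\mathcal G$. Then $v_\ell(t)>u(x)$, where $x=x_\ell(t)$. Let $\zeta$ be a minimizer in (3.3). If $\zeta\in\Sigma^+$, then $e^+>0$ and $\chi=0$.

If $\zeta\notin\Sigma^+$, we claim that the ray through $\zeta$ and $x$ crosses $\{t=0\}$ before $x$, at a point $(0,z',\varphi(z'))$ with $z'\in D$. Fix an interior time $\tau_1>\delta^+$ of $R$.

- If $t\ge\tau_1$, both $\zeta$ and $x$ are within $O(\eta)$ of $R$. The segment $[\zeta,x]$ is then as close as we wish to a segment of $R$ reaching the time $\tau_1$, provided $\eta$ is small.
- If $\tau^+\le t\le\tau_1$, then $x$ tends to an interior point of $R$ as $\ell\to0$. So $[\zeta,x]$ tends to a segment of $R$.

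In both cases Lemma 4.2 proves the claim. Since $v_\ell(t)>u(x)$, the points $\ell(t)$ and $(0,z',\varphi(z'))$ satisfy $|\Delta v|>d$. By (4.3), $1+t\kappa(z,p;z')<0$.

For $t\le\tau^-$ we may assume $x\in K$, and we use the second formula of (3.3). Its maximizer lies in $\Sigma^-$ or within $\eta$ of $x_*$, and the same argument applies. ∎

Property P3 follows from Lemmas 4.4 and 4.2 and from (4.3).

### 4.4 The equation

We may assume in P4 that $\tau^\pm$ are interior times of $R$. Let $E$ be the set of points $z$ considered there. Along the map $(t,z)\mapsto\ell_z(t)$ we have, almost everywhere,
$$dy=p\,dt+(1+tD^2\varphi)\,dz,\qquad dw=p\cdot dy-\tfrac12|p|^2dt.$$
The second relation defines a null hyperplane, which projects isomorphically onto the tangent space of $M$. Hence the Jacobian of $(t,z)\mapsto x_{\ell_z}(t)$ is $W(t,\ell_z)\det(1+tD^2\varphi)$, for a smooth positive function $W$. Define
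$$H(t,\ell)=W(t,\ell)\,h(x_\ell(t))\,\chi(t,\ell).$$

The ray $R$ meets the interior of the supports of $f$ and $g$. The times at which nearby lines enter and leave these convex sets are therefore Lipschitz in $\ell$. Together with Lemma 4.3, this gives P1.

By Lemma 4.4, the ray of $z\in E$ occupies the times $I(z)\cap\{\chi=1\}$, up to endpoints and to a part where $h=0$. For $z=0$ this gives P2. The integral of $h$ over any measurable union of rays is zero, and rays have disjoint interiors. The area formula now gives P4, and Proposition 4.1 is proved. ∎

The same computation identifies $J\,ds$ with a constant multiple of $W\det(1+tD^2\varphi)\,dt$. Thus, on almost every one of these rays,
$$\sigma\,W\det(1+tD^2\varphi)\,\frac{dt}{ds}=\int_{I(z)\cap(-\infty,t)}H(t',\ell_z)\det(1+t'D^2\varphi)\,dt'. \tag{4.4}$$

## 5 Proof of Theorem 2.3

**Strategy of the proof.** We show, using only P1–P4, that $\varphi$ is $C^{2,\beta}$ near $0$. There are two steps.

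1. Some blow-up of $\varphi$ at $0$ is a quadratic polynomial (Proposition 5.3). This is where the dimension matters.
2. A solution that is close to a quadratic polynomial at one small scale is $C^{2,\beta}$ (Proposition 5.7).

Properties P1–P4 are invariant under *time reversal*, that is, under $\varphi\to-\varphi$ and $H(t,z,w_0,p)\to-H(-t,z,-w_0,-p)$. We write $q(z)=|z|^2/2$, and $\Gamma$ for the convex envelope.

### 5.1 Two comparison lemmas

**Lemma 5.1.** *Suppose that (4.1) holds at $z$. Let $S\le D^2\varphi(z)$ be a symmetric matrix, and let $m^\pm$ satisfy $m^-\le S\le m^+$ and $m^\pm\le\kappa^\pm(z)$. If $t_{\ell_z}\in I(m^-,\kappa^+(z))$, then*
$$\int_{I(m^-,m^+)}H(t,\ell_z)\det(1+tS)\,dt\ge0.$$

*Proof.* Lowering $\kappa^-$ to $m^-$ in (4.1) removes times where $H\le0$, so the integral becomes nonnegative. On the remaining interval, the ratio $\det(1+tS)/\det(1+tD^2\varphi)$ is positive and nonincreasing. Since $H$ changes sign once, from $+$ to $-$, multiplying by this ratio keeps the integral nonnegative. Finally, lowering $\kappa^+$ to $m^+$ adds times where $H\ge0$. ∎

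The next lemma is a variant of the argument of [ALL].

**Lemma 5.2.** *Let $\psi$ be continuous on a closed disc $\overline B$, let $G\subset B$ be open, and let $A$ be a positive definite matrix. Suppose that at every point of $G\cap\{\Gamma\psi=\psi\}$, a paraboloid of fixed opening touches $\psi$ from above, and that $A:D^2\psi\le c$ at almost every such point.*

*Let $O\subset B$ be open, and suppose that the planes supporting $\Gamma\psi$ at points of $O$ touch $\psi$ only in $G$. Then $A:D^2\Gamma\psi\le c$ in $O$, in the sense of distributions.*

*Proof.* Let $\psi^*$ be the Legendre transform of $\psi$. Let $\mathcal X$ be the open set of slopes whose supporting planes touch $\psi$ only in $G$. On the contact set in $G$, the map $\nabla\psi$ is locally Lipschitz, and its image contains $\mathcal X$. By the area formula, almost every $X\in\mathcal X$ equals $\nabla\psi(z)$ for a density point $z$ of the contact set at which $D^2\psi$ exists, is invertible, and satisfies the inequality.

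Consequently, almost everywhere in $\mathcal X$, the matrix $D^2\psi^*(X)=D^2\psi(z)^{-1}$ belongs to $\{S>0:A:S^{-1}\le c\}$. This set is closed, convex, and stable under adding nonnegative matrices. It therefore contains the Hessians of the mollifications of $\psi^*$ on compact subsets of $\mathcal X$. The Legendre transforms of these mollifications converge to $\Gamma\psi$, and they eventually satisfy the inequality on any compact subset of $O$. ∎

### 5.2 Existence of a quadratic blow-up

**Proposition 5.3.** *For some sequence $r_j\to0$, the functions $r_j^{-2}\varphi(r_j\,\cdot)$ converge locally uniformly to a quadratic form.*

Let $\lambda_0$ and $\Lambda_0$ be the lower and upper limits of $\varphi/q$ at $0$. Put $\lambda_*=-1/\delta^+$ and $\Lambda_*=1/|\delta^-|$; these are infinite in the power case. By P2,
$$\lambda_*<\kappa^-(0)\le\lambda_0\le\Lambda_0\le\kappa^+(0)<\Lambda_*.$$

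**A curve of quadratic solutions.** On $(\lambda_*,\lambda_0]\times[\Lambda_0,\Lambda_*)$ define
$$\Phi(\lambda,\Lambda)=\int h_0(t)\,(1+t\lambda)_+(1+t\Lambda)_+\,dt.$$
Since $th_0\le0$, both partial derivatives of $\Phi$ are continuous and negative. For fixed $\Lambda$, we have $\Phi>0$ when $\lambda$ is near $\lambda_*$. For fixed $\lambda$, we have $\Phi<0$ when $\Lambda$ is near $\Lambda_*$.

By time reversal we may assume $\Phi(\lambda_0,\Lambda_0)\ge0$. The equation $\Phi=0$ then defines a continuous, strictly decreasing function $\Lambda=\Lambda(\lambda)\ge\Lambda_0$ on $(\lambda_*,\lambda_0]$. It tends to $\Lambda_*$ as $\lambda\downarrow\lambda_*$. In the power case, for large $|\lambda|$, the equation gives
$$|\lambda|^{-k-1}(1+\Lambda/|\lambda|)\asymp\Lambda^{-k-1}(1+|\lambda|/\Lambda),$$
so that $\Lambda\asymp|\lambda|$.

**Envelopes.** Fix $\lambda\in(\lambda_*,\lambda_0)$ and $\Lambda=\Lambda(\lambda)$. On a small disc, $\varphi-\lambda q$ and $\Lambda q-\varphi$ both lie between positive multiples of $q$. On this disc put
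$$\varphi^-=\lambda q+\Gamma(\varphi-\lambda q)\ \le\ \varphi\ \le\ \varphi^+=\Lambda q-\Gamma(\Lambda q-\varphi).$$
For either convex envelope, a supporting plane at $z$ has slope $O(|z|)$ and touches only at points of size $O(|z|)$. In particular, near $0$ the functions $\varphi^\pm$ do not depend on the disc.

At contact points of $\varphi^-$ tending to $0$, we have $\kappa^-\ge\min(\lambda,\kappa^-(0))-o(1)$. By P3 it follows that
$$\kappa^+\le\overline\Lambda<\Lambda_*\quad\text{at the contact points of $\varphi^-$ near }0. \tag{5.1}$$
Here $\overline\Lambda$ is locally uniform in $\lambda$. In the power case, $\overline\Lambda\le C|\lambda|$ for large $|\lambda|$.

**Lemma 5.4.** *There is $C_0\ge1$, bounded for $\lambda$ in compact subsets of $(\lambda_*,\lambda_0]$, with the following property. The eigenvalues $\lambda_1\ge\lambda_2$ of $D^2\varphi^-$ satisfy, almost everywhere as $z\to0$,*
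$$\lambda_2\ge\lambda,\qquad \lambda_2-\lambda\le C_0(\Lambda-\lambda_1)+o(1).$$
*Those of $D^2\varphi^+$ satisfy $\lambda_1\le\Lambda$ and $\Lambda-\lambda_1\le C_0(\lambda_2-\lambda)+o(1)$.*

*Proof.* By (5.1) and P4, equation (4.1) holds at almost every contact point of $\varphi^-$ near $0$. There the eigenvalues of $D^2\varphi$ satisfy $\lambda\le\lambda_2\le\lambda_1\le\overline\Lambda$. We also have $\kappa^+(z)\ge\kappa^+(0)-o(1)$. Apply Lemma 5.1 with
$$S=D^2\varphi(z),\qquad m^-=\min(\lambda,\kappa^-(0))-o(1),\qquad m^+=\max(\lambda_1,\kappa^+(0)-o(1)).$$
It gives
$$F(\lambda_1,\lambda_2):=\int_{\{1+t\lambda>0\}}h_0\,(1+t\lambda_1)_+(1+t\lambda_2)\,dt\ge-o(1).$$

The function $F$ is Lipschitz and nonincreasing in each variable, and $F(\lambda_1,\lambda)=\Phi(\lambda,\lambda_1)$. So $F\ge0$ implies first that $\lambda_1\le\Lambda$, and then that
$$0\le F(\Lambda,\lambda_2)+C(\Lambda-\lambda_1)=(\lambda_2-\lambda)\,\partial_\lambda\Phi(\lambda,\Lambda)+C(\Lambda-\lambda_1).$$
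By compactness, $C_0\lambda_1+\lambda_2\le C_0\Lambda+\lambda+o(1)$ at almost every contact point. The left side is the maximum of $A:D^2\varphi$ over the matrices $A$ with eigenvalues $C_0$ and $1$. Lemma 5.2 transfers each of these linear inequalities to $\varphi^-$, which is therefore $C^{1,1}$ near $0$. Time reversal gives the statement for $\varphi^+$. ∎

**The envelopes agree to second order.** Normalize all functions by subtracting $\frac12(\lambda+\Lambda)q$ and dividing by $\frac12(\Lambda-\lambda)$. This sends $\lambda,\Lambda$ to $-1,1$. It sends $[\lambda_0,\Lambda_0]$ into $[-\nu,\nu]$ for some $\nu<1$, and $\overline\Lambda$ to a number at most $L$, for some $L\ge1$.

Let $\mathcal F$ be the set of limits $(\psi^-,\psi^+)$ of the normalized pairs $r^{-2}\varphi^\pm(r\,\cdot)$ as $r\to0$. It is compact and invariant under quadratic rescaling. By Lemma 5.4,
$$-1\le D^2\psi^\pm\le1,\qquad|\psi^\pm|\le\nu q. \tag{5.2}$$
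Put
$$\Delta(\lambda)=\max\{\psi^+(z)-\psi^-(z):(\psi^-,\psi^+)\in\mathcal F,\ |z|=1\}.$$

**Lemma 5.5.** *There is $\Delta_0(\nu,L)>0$ such that $\Delta\le\Delta_0$ implies $\Delta=0$.*

*Proof.* We first bound $p=\nabla\psi^-(y)$. By (5.2), for all $z$,
$$\pm\big(\psi^-(y)+p\cdot(z-y)\big)-q(z-y)\le\nu q(z).$$
Maximizing each inequality in $z$ and adding gives $|p|^2\le\nu|y|^2$.

Let $\mu=(1+\nu)/2$. Choose $\varepsilon_0>0$ with $\mu+\varepsilon_0<1$ and $\mu(1-\varepsilon_0L)>\nu$. For $0<\varepsilon\le\varepsilon_0$, put
$$\Theta_\varepsilon(x,y)=\psi^+(x)-\psi^-(y)-\frac{|x-y|^2}{2\varepsilon}-\frac{\varepsilon\mu}2|y|^2.$$
Let $\theta(\varepsilon)$ be the maximum of $\Theta_\varepsilon$ over $\mathcal F$ and over $|x|^2+|y|^2=1$. This is a continuous function of $\varepsilon$.

We claim that $\theta(\varepsilon)\ne0$. Otherwise, by scale invariance, $\Theta_\varepsilon\le0$ everywhere, and some pair attains the value $0$ at a point $(x,y)\ne(0,0)$. Along a subsequence of the rescalings that define this pair, one of three cases occurs.

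*Case 1: $y$ stays away from the contact points of $\varphi^-$.* Then $y$ is a convex combination of at most three contact points, each at a distance bounded below. One of them has weight at least $1/3$. So in the limit $\psi^-+q$ is affine on a segment $[y-e,y+e]$ with $e\neq0$. By (5.2), the second difference of $\Theta_\varepsilon$ with increment $((1-\varepsilon)e,e)$ is at least
$$\big(1-(1-\varepsilon)^2-\varepsilon-\varepsilon\mu\big)|e|^2=\varepsilon(1-\varepsilon-\mu)|e|^2>0.$$
This is impossible at a maximum.

*Case 2: $x$ stays away from the contact points of $\varphi^+$.* Then $\psi^+-q$ is affine on some segment $[x-e,x+e]$. The second difference with increment $(e,(1-\varepsilon)e)$ is at least
$$\big(1-(1-\varepsilon)^2(1+\varepsilon\mu)-\varepsilon\big)|e|^2=\varepsilon(1-\varepsilon)(1-\mu+\varepsilon\mu)|e|^2>0.$$
This is again impossible.

*Case 3: both $x$ and $y$ are limits of the respective contact points.* By (5.1), $\psi^+(x)\le\psi^-(y)+p\cdot(x-y)+Lq(x-y)$. Hence
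$$\Theta_\varepsilon(x,y)\le\sqrt\nu\,|y||x-y|-\Big(\frac1\varepsilon-L\Big)\frac{|x-y|^2}2-\frac{\varepsilon\mu}2|y|^2. \tag{5.3}$$
The right side is negative definite, by the choice of $\varepsilon_0$. This contradiction proves the claim.

By (5.2), inequality (5.3) holds at all points once $\Delta|x|^2$ is added to its right side. So $\theta(\varepsilon_0)<0$ if $\Delta\le\Delta_0(\nu,L)$. By the claim, $\theta(\varepsilon)<0$ for all $\varepsilon\le\varepsilon_0$. Taking $x=y$ and letting $\varepsilon\to0$ gives $\Delta=0$. ∎

**Lemma 5.6.** *We have $\Delta(\lambda)=0$ for all $\lambda\in(\lambda_*,\lambda_0)$.*

*Proof.* Regard $\lambda<\lambda_0$ and $\Lambda>\Lambda_0$ as independent for a moment. Then $\varphi^-$ is concave in $\lambda$ and $\varphi^+$ is convex in $\Lambda$. So $\limsup_{z\to0}(\varphi^+-\varphi^-)/q$ is a finite convex function of $(\lambda,\Lambda)$, and $\Delta$ is continuous. The numbers $\nu$ and $L$ can be chosen locally uniformly. By Lemma 5.5, the set $\{\Delta=0\}$ is open and closed.

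It remains to show that this set is nonempty. We check that, as $\lambda\downarrow\lambda_*$, the number $\nu$ stays away from $1$, $L$ stays bounded, and $\Delta\to0$.

In the power case, the first two facts follow from $\Lambda\asymp|\lambda|$ and (5.1). The third follows from $\Delta\le(\Lambda_0-\lambda_0)/(\Lambda-\lambda)$.

In the gap case, $(\lambda,\Lambda)$ tends to the finite pair $(\lambda_*,\Lambda_*)$. So $\nu$ stays away from $1$, and we may take $L\to1$. We work with normalized functions. Let $y$ be a contact point of $\varphi^-$ near $0$. There are weights $\theta_i$ and points $z_i$, with $|z_i|\le C(\nu)|y|$ and $\sum\theta_iz_i=y$, such that
$$\varphi^+(y)=\sum\theta_i\big(\varphi(z_i)-q(z_i-y)\big).$$
By (5.1), $(\varphi^+-\varphi^-)(y)\le C(\nu)(L-1)|y|^2$.

Any point $z$ near $0$ lies in a simplex on which $\varphi^-+q$ is affine, and whose vertices are such contact points, of size at most $C(\nu)|z|$. Moreover $D^2\varphi^+\ge-1-o(1)$ by Lemma 5.4. The same bound therefore holds at $z$, up to $o(|z|^2)$. Thus $\Delta\le C(\nu)(L-1)\to0$. ∎

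*Proof of Proposition 5.3.* Choose $z_j\to0$ with $\varphi(z_j)/q(z_j)\to\lambda_0$ and $z_j/|z_j|\to e$. Put $r_j=|z_j|$. By Lemma 5.6, a subsequence of $r_j^{-2}\varphi(r_j\,\cdot)$ converges locally uniformly to a $C^{1,1}$ function $\psi$. This function is also the limit of the rescalings of $\varphi^\pm$, for every $\lambda<\lambda_0$.

The inequalities of Lemma 5.4 are convex conditions on the Hessian, so they pass to $\psi$. Let $\lambda\uparrow\lambda_0$ and put $\Lambda=\Lambda(\lambda_0)$. The eigenvalues of $D^2\psi$ are then $\Lambda-s_1\ge\lambda_0+s_2$, where
$$0\le s_2\le C_0s_1,\qquad0\le s_1\le C_0s_2.$$

The function $\psi-\lambda_0q$ is convex and nonnegative, and it vanishes at $0$ and at $e$. So its gradient vanishes on the segment $[0,e]$. Let $Q$ have eigenvalue $\lambda_0$ on $e$ and eigenvalue $\Lambda$ on $e^\perp$. Put $U=\psi-\frac12Qz\cdot z$, so that $\nabla U=0$ on $[0,e]$.

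The trace of $D^2U$ is $s_2-s_1$. By the triangle inequality for traceless parts, its two eigenvalues differ by at least $s_1+s_2$. The Lipschitz map $Z=\partial_1U-i\partial_2U$ therefore satisfies
$$|\partial_{\bar z}Z|\le\frac{C_0-1}{C_0+1}\,|\partial_zZ|\quad\text{almost everywhere.}$$
By Stoilow's factorization [AIM, Chapter 5], $Z$ is a holomorphic function composed with a homeomorphism. It vanishes on a segment, so it vanishes identically. Hence $\psi=\frac12Qz\cdot z$. ∎

### 5.3 Improvement of flatness

**Proposition 5.7.** *The function $\varphi$ is $C^{2,\beta}$ near $0$.*

Consider a centre $z$, a radius $r$, and a polynomial $P$ of degree at most two with Hessian $Q$. Define the excess
$$\mathcal E(z,r,P)=r^{\alpha/2}+\sup_{z'\in D}\frac{|\varphi-P|(z')}{r^2(1+|z'-z|/r)^{5/2}}.$$
For $|z'-z|\ge r$, put
$$\bar\kappa(z')=\frac{2\big(\varphi(z')-P(z)-\nabla P(z)\cdot(z'-z)\big)}{|z'-z|^2}.$$
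Let $\mathcal D$ be the least number with two properties: $|z|,|\nabla P(z)|\le\mathcal D$, and the eigenvalues of $Q$ and all the values $\bar\kappa(z')$ lie in $[\kappa^-(0)-\mathcal D,\ \kappa^+(0)+\mathcal D]$.

**Lemma 5.8.** *There are $\theta\in(0,\frac12)$, $\eta_0>0$ and $C$ with the following property. If $\mathcal E,\mathcal D\le\eta_0$, there is a polynomial $P'$ of degree at most two such that*
$$\mathcal E(z,\theta r,P')\le\theta^\beta\mathcal E(z,r,P),\qquad|P'-P|(z')\le C\mathcal E\,(r+|z'-z|)^2.$$

*Proof.* Take a sequence along which $\varepsilon=\mathcal E\to0$ and $\mathcal D\to0$. We omit its index. Put
$$V(x)=\frac{(\varphi-P)(z+rx)}{\varepsilon r^2},\qquad\text{so that }|V(x)|\le(1+|x|)^{5/2}.$$
It suffices to show that a subsequence converges locally uniformly to a polynomial $V_\infty$ of degree at most two. Indeed, the coefficients of $V_\infty$ are then bounded by an absolute constant. The polynomial $P'=P+\varepsilon r^2V_\infty((\cdot-z)/r)$ has excess at most $(\theta^{\alpha/2}+C\theta^{1/2}+o(1))\varepsilon$ at radius $\theta r$. For a fixed small $\theta$ this is below $\theta^\beta\varepsilon$, and the lemma follows by contradiction.

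*Step 1: the linearized operator.* Let $N=\varepsilon^{-1/4}$, and let $\lambda\le\Lambda$ now denote the eigenvalues of $Q$. Taking the infimum and supremum over $|z'-z|\ge Nr$, put
$$m^-=\min(\lambda,\inf\bar\kappa),\qquad m^+=\max(\Lambda,\sup\bar\kappa),\qquad I=I(m^-,m^+).$$
With $\ell=(z,P(z),\nabla P(z))$, define
$$c=\frac1\varepsilon\int_IH(t,\ell)\det(1+tQ)\,dt,\qquad A=-\int_It\,H(t,\ell)\operatorname{cof}(1+tQ)\,dt.$$
Since $\mathcal D\to0$, the interval $I$ eventually contains each compact subset of $I(0)$. By P1 and P2, $A$ is bounded and uniformly positive definite.

*Step 2: the endpoints.* Fix $L\ge1$; constants may now depend on $L$. On $\overline B_{4L}$ let $V^-=\Gamma(V+Nq)-Nq$. Since $V$ is bounded, the paraboloids supporting $V^-$ at points of $B_{2L}$ touch $V$ only in $B_{3L}$. At a contact point $x\in B_{3L}$, their slope $\xi$ satisfies $|\xi|\le C\sqrt N$.

Put $\hat z=z+rx$ and $\hat p=\nabla P(\hat z)+\varepsilon r\xi$. For $z'=z+rx'$, write $\hat\kappa=\kappa(\hat z,\hat p;z')$. Then
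$$\hat\kappa=\frac{Q(x'-x)\cdot(x'-x)+2\varepsilon\big(V(x')-V(x)-\xi\cdot(x'-x)\big)}{|x'-x|^2},\qquad\bar\kappa=\frac{Qx'\cdot x'+2\varepsilon V(x')}{|x'|^2}.$$

If $|x'|\le N$, contact and the growth of $V$ give $\hat\kappa\ge\lambda-C\varepsilon N$.

If $|x'|\ge N$, both $\hat\kappa$ and $\bar\kappa$ are within $C\varepsilon|x'|^{1/2}$ of $[\lambda,\Lambda]$, and they differ by at most $C(1+\varepsilon|x'|^{1/2})/|x'|$. Therefore $(\lambda-\hat\kappa)_+^2$ and $(\lambda-\bar\kappa)_+^2$ differ by at most $C(\varepsilon N^{-1/2}+\varepsilon^2)$. The same is true of $(\hat\kappa-\Lambda)_+^2$ and $(\bar\kappa-\Lambda)_+^2$.

Since $\varepsilon^2N^2=o(\varepsilon)$, we obtain, uniformly in $x$,
$$(\lambda-\kappa^-(\hat z))_+^2\le(\lambda-m^-)^2+o(\varepsilon),\qquad(\kappa^+(\hat z)-\Lambda)_+^2\ge(m^+-\Lambda)^2-o(\varepsilon). \tag{5.4}$$
In particular $\kappa^-(\hat z)\ge\kappa^-(0)-o(1)$. By P3, $\kappa^+(\hat z)$ is bounded. By P4, equation (4.1) holds at almost every contact point.

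*Step 3: the inequality at contact points.* At such a point, $D^2\varphi=Q+\varepsilon X$ with $X=D^2V\ge-N$. Choose $C_1$ so that $A:Y\ge2N$ whenever $Y\ge-N$ has an eigenvalue equal to $C_1N$. Let $X'$ be $X$ with its eigenvalues truncated above at $C_1N$. Apply Lemma 5.1 with $S=Q+\varepsilon X'$ and
$$\hat m^-=\min\big(\kappa^-(\hat z),\,m^-,\,\lambda-\varepsilon N\big),\qquad\hat m^+=\min\big(\kappa^+(\hat z),\,\max(m^+,\Lambda+C_1\varepsilon N)\big).$$

By (5.4), and because $\hat m^+\ge\Lambda-\varepsilon N$,
$$(\lambda-\hat m^-)^2=(\lambda-m^-)^2+o(\varepsilon),\qquad(\hat m^+-\Lambda)_+^2=(m^+-\Lambda)^2+o(\varepsilon).$$
Let $I'$ be the symmetric difference of $I$ and $I(\hat m^-,\hat m^+)$, restricted to the bounded range of times on which $H$ is supported. It has measure $O(\sqrt\varepsilon)$.

At the time $t=-1/m$, we have $|\det(1+tQ)|\le C\min(|m-\lambda|,|m-\Lambda|)$. Integrating in $m$ gives $\int_{I'}|\det(1+tQ)|\,dt=o(\varepsilon)$. Replacing $\ell_{\hat z}$ by $\ell$ costs $O(r^\alpha)=O(\varepsilon^2)$. Expanding the determinant, Lemma 5.1 therefore reads
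$$0\le\varepsilon c-\varepsilon A:X'+o(\varepsilon)+O(\varepsilon^{3/2}N+\varepsilon^2N^2).$$
That is, $A:X'\le c+o(1)$. If $c\le N$, no truncation can have occurred, so $X'=X$. Lemma 5.2 then gives
$$A:D^2V^-\le c+o(1)\quad\text{in }B_{2L}. \tag{5.5}$$

By time reversal, if $c\ge-N$, the upper envelope $V^+=Nq-\Gamma(Nq-V)$ satisfies $A:D^2V^+\ge c-o(1)$ in $B_{2L}$. The functions $V^\pm$ are bounded. Test the first inequality against a cutoff when $c\le0$, and the second when $c\ge0$. This shows that $c$ is bounded, so both inequalities hold.

*Step 4: convergence.* By (5.5), $A:D^2V^-$ is bounded in $L^1_{\rm loc}(B_{2L})$. Hence $V^-$ is precompact in $L^1(B_L)$. The Calderón–Zygmund weak $L^1$ estimate gives
$$\big|B_L\cap\{|D^2V^-|\ge N\}\big|\le C/N.$$
At almost every point where $V^-<V$, the matrix $D^2V^-$ has the eigenvalue $-N$. So $V^-=V$ outside a subset of $B_L$ of measure $o(1)$. The same holds for $V^+$.

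Along a subsequence, $A\to A_\infty$ and $c\to c_\infty$, and both $V^\pm$ converge in $L^1(B_L)$ to one function $V_\infty$. This function solves $A_\infty:D^2V_\infty=c_\infty$. The mean value inequalities give $V^-\ge V_\infty-o(1)$ and $V^+\le V_\infty+o(1)$ on $B_{L/2}$. Thus $V\to V_\infty$ uniformly there.

Let $L\to\infty$ along a diagonal subsequence. The limit is an entire solution bounded by $(1+|x|)^{5/2}$, and so it is a polynomial of degree at most two. ∎

*Proof of Proposition 5.7.* Let $P$ be the quadratic form of Proposition 5.3. Its Hessian lies between $\kappa^-(0)$ and $\kappa^+(0)$. Since $|\varphi|\le Cq$, the quantities $\mathcal E(z,r_j,P)$ and $\mathcal D$ are as small as we wish for all $|z|\le c_0r_j$, provided $c_0$ is small and $j$ is large.

One application of Lemma 5.8 increases $\mathcal D$ by at most $C\theta^{-2}\mathcal E$. These increments are summable, so the lemma can be iterated at every such centre. It gives uniform approximation of $\varphi$ by quadratic polynomials to order $2+\beta$. Campanato's criterion concludes the proof. ∎

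### 5.4 Conclusion

For $z'$ close to $z$, Taylor's formula shows that $\kappa(z,\nabla\varphi(z);z')$ is $\beta$-Hölder in $z$ when $z'-z$ is held fixed. For $z'$ away from $z$, it is Lipschitz in $z$ when $z'$ is held fixed. So $\kappa^\pm$ are $\beta$-Hölder near $0$.

Fix a compact interval of interior times of $R$. By Lemma 4.4, the ray of every sufficiently small $z$ contains this interval, and this ray is active. On the interval we have $1+tD^2\varphi>0$, so $(t,z)\mapsto x_{\ell_z}(t)$ is a $C^{1,\beta}$ local diffeomorphism.

The unit tangent $\nabla u$ of the rays is therefore $C^{1,\beta}$. By (4.4) and P1, $\sigma$ is $C^\beta$. Theorem 2.3 is proved. ∎

## 6 Proof of Theorems 2.1 and 2.2

Let $\mathcal N$ be the union of the interiors of the active rays. It is open by Theorem 2.3. On $\mathcal N$ we take the continuous representative of $\sigma$, and elsewhere we put $\sigma=0$.

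**Lemma 6.1.** *Assume the setting of Theorem 2.1 with $x\in\Omega$, or the setting of Theorem 2.2 with strictly convex bodies. Let $x_j\to x$ be interior points of generic rays at which (3.1) gives $\sigma(x_j)\ge c>0$. Then a subsequence of these rays converges to a segment of an active ray, and $x\in\mathcal N$.*

*Proof.* Write $\sigma J$ as the integral of $\pm hJ$ over the shorter side of the ray. Then (3.2) gives
$$\sigma(\gamma(s))\le2^{n-1}\|h\|_\infty\min(s-a,\,b-s).$$
So the rays extend a definite distance on both sides of $x_j$. By (3.2) again, on the support of $h$ the density $J$ is at most a fixed multiple of its value at $x_j$. Since $\sigma J\le\int h_+J=\int h_-J$, both $\int h_+\,ds$ and $\int h_-\,ds$ are bounded below.

A subsequence of the rays converges to a segment of a ray that has $x$ in its interior. In the first setting this ray passes through $\Omega$, so the line integrals converge and the ray is active. In the second setting it cuts chords of positive length in both closed bodies. By strict convexity it meets both interiors, so it is active. ∎

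The lemma shows that our representative agrees with (3.1) almost everywhere, and that it is continuous at the points outside $\mathcal N$. This proves both statements on the continuity of $\sigma$.

*Proof of Theorem 2.1.* Let $x=\gamma(s)\in\mathcal N\cap\Omega$. Near its ray, $J$ can be chosen positive and Hölder continuous, and the balance of mass holds on every ray by continuity. Since
$$\int_s^bgJ-\sigma(x)J(s)=\int_s^bfJ>0,$$
the solution $s'$ of (3.1) corresponds to a point of $\Omega$ interior to the ray. Because $g$ is positive there, $s'$ is a Hölder function of $x$ nearby.

On a generic ray, (3.2) gives $\int_s^{s'}J\ge J(s)(s'-s)/n$. Hence
$$d(x,T(x))\le\frac{n\,\sigma(x)}{\inf_\Omega g}.$$
So $T$, extended by the identity outside $\mathcal N$, is continuous on $\Omega$ and fixes the zeros of $\sigma$.

The same argument, with $f$ and $g$ exchanged and the rays reversed, gives a continuous monotone map from $g$ to $f$. The two maps are inverse to each other on generic rays, and hence everywhere. ∎

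*Proof of Theorem 2.2.* We have $\Omega_i'=\Omega_i\cap\mathcal N$, which is open. It has full measure, because a generic ray that meets one body must meet the other.

For $x=\gamma(s)\in\Omega_0'$, we have $0<\int_a^sfJ<\int_a^bgJ$. So (3.1) places $T(x)$ in $\Omega_1'$. As above, $T$ is Hölder continuous near $x$. The same is true of its inverse, which proves point 1.

Now let the bodies be strictly convex, and let $x\in\Omega_0$ be interior to a ray. Generic rays through points tending to $x$ continue to $\Sigma$, so they travel a definite distance inside $\Omega_0$. By (3.1) and (3.2), $\sigma$ is bounded below on them a short fixed distance further on. By Lemma 6.1 they converge to a segment of an active ray, and this must be the ray of $x$. Thus $x\in\Omega_0'$.

By (3.3), every other point of $\Omega_0$ is an endpoint of a ray. The argument for $\Omega_1$ is symmetric. ∎

**Remark.** In Theorem 2.2, suppose that the densities and the boundaries are $C^\infty$. Suppose also that an active ray contains both of its closed chords in its interior. Near this ray, (4.1) is a local elliptic equation with smooth coefficients. Proposition 5.7 and Schauder theory then show that $T$ is $C^\infty$ near the points of the ray in $\Omega_0$.
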